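\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,parskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Divergence of eigenfunction expansions for elliptic systems]{Almost everywhere divergence of eigenfunction expansions for elliptic systems with constant coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 {\it Mathematics Subject Classification.} 42B08, 42B25, 35P10.}
\thanks{{\it Key words and phrases.} Luzin's problem, elliptic system, Maxwell operator, conical refraction, Weyl multiplier, Rademacher--Menshov inequality.}

\begin{abstract}
Luzin's problem for a self-adjoint differential operator with constant coefficients asks whether the spectral expansion of every square integrable function converges almost everywhere. We show that the answer is negative for systems in three or more variables. If the principal symbol has a conical point, then there is a continuous function whose partial sums are unbounded almost everywhere, and they can be made to exceed any prescribed rate $o((\log\lambda)^{1/4})$. This applies to the Maxwell operator of every biaxial crystal, to elasticity in cubic crystals, and to $2\times2$ elliptic systems arbitrarily close to the Laplacian. We also exhibit an elliptic system which attains the Rademacher--Menshov bound. The scalar problem, which includes spherical summation, is not settled here.
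\end{abstract}

\maketitle

\section{Introduction}
This paper deals with the pointwise behaviour of the spectral expansion of a system of differential operators
\begin{align}\label{op}
A=A(D)=\sum_{|\gamma|\le d}A_\gamma D^\gamma,\qquad D=-i\nabla,\quad d\ge1,
\end{align}
whose coefficients $A_\gamma$ are constant Hermitian $r\times r$ matrices. The underlying space $X$ is either $\mathbb T^n=(\mathbb R/2\pi\mathbb Z)^n$ or $\mathbb R^n$.

Let us fix the terminology. We write $A(\xi)$ for the symbol of \eqref{op} and $A^0(\xi)=\sum_{|\gamma|=d}A_\gamma\xi^\gamma$ for the principal symbol. The operator is self-adjoint on $L^2(X;\mathbb C^r)$, and the partial sums of the expansion of $f$ are defined by
\begin{align}\label{sums}
\widehat{S_\lambda f}(\xi)=\mathbf 1_{[-\lambda,\lambda]}(A(\xi))\,\widehat f(\xi),\qquad\lambda>0.
\end{align}
For an elliptic operator on the torus, these are the partial sums of the eigenfunction series of $f$ in the natural order. For $A=-\Delta$ they are the spherical Fourier sums. One always has $S_\lambda f\to f$ in $L^2$. By \emph{Luzin's problem} for $A$ we mean the question whether the convergence holds almost everywhere for every $f\in L^2$.

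Two examples come from crystal physics. The magnetic field in a homogeneous crystal with permittivity $\varepsilon$, a real positive definite matrix, is governed by the Maxwell operator
\begin{align}\label{maxwell}
A=\operatorname{curl}\,\varepsilon^{-1}\operatorname{curl},
\end{align}
which is elliptic on divergence free fields. The crystal is called biaxial if $\varepsilon$ has three distinct eigenvalues, which is the generic case. The elasticity operator of a cubic crystal has the symbol
\begin{align}\label{cubic}
A(\xi)=c_{44}|\xi|^2+(c_{12}+c_{44})\,\xi\otimes\xi+(c_{11}-c_{12}-2c_{44})\operatorname{diag}(\xi_1^2,\xi_2^2,\xi_3^2),
\end{align}
where $c_{44}>0$ and $c_{11}>c_{12}$.

For ordinary Fourier series the problem was solved affirmatively by Carleson \cite{carleson}, and Fefferman \cite{feff1} extended the result to sums over the dilates of a polygon. For the Laplacian in two or more variables it is open. We refer to \cite{ain} for the background on spectral expansions of elliptic operators. Carbery and Soria \cite{carsor} proved convergence of spherical partial integrals under a logarithmic smoothness assumption, and an iterated logarithm suffices along second-order lacunary sets of radii \cite{cgmt}. For every elliptic $A$ on the torus, the Rademacher--Menshov theorem \cite{kassaa} gives $S_\lambda f=o(\log\lambda)$ almost everywhere. It also gives convergence whenever
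\begin{align}\label{weyl}
\|\omega(|D|)^{\frac12}f\|_{L^2}<\infty
\end{align}
with $\omega(t)=\log^2(2+t)$.

The known negative results for trigonometric series in $L^2$ use some freedom in the order of summation. This is the case for divergent rearrangements \cite{kassaa}, for unrestricted rectangular sums \cite{feff2}, and for sums over variable triangles or discs with variable centres \cite{kara2}. The sums \eqref{sums} have a single parameter, and their order is dictated by a fixed polynomial. As far as we know, no elliptic operator or system with constant coefficients was known to have a divergent $L^2$ expansion.

\subsection*{Divergence for systems with a conical point}
Let $\zeta\in\mathbb R^n$, let $a\neq0$ be an eigenvalue of $A^0(\zeta)$, and let $\Pi$ be the orthogonal projection onto its eigenspace. The first order splitting of this eigenvalue is described by the Hermitian matrices
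\begin{align}\label{lin}
L(\nu)=\Pi\,(\nu\cdot\nabla A^0)(\zeta)\,\Pi,\qquad\nu\in\mathbb R^n.
\end{align}
We call $(\zeta,a)$ a \emph{conical point} of $A$ if the matrices $L(\nu)$ do not all commute. Euler's identity gives $L(\zeta)=da\,\Pi$, so conical points can occur only when $n\ge3$ and $r\ge2$. Our main result is that a single conical point forces divergence.

\begin{thm}\label{div}
Let $X=\mathbb T^n$ or $\mathbb R^n$, and suppose that $A$ has a conical point.
\begin{enumerate}[(i)]
\item For every positive function $\psi(\lambda)=o((\log\lambda)^{1/4})$ there is a bounded continuous $f\in L^2(X;\mathbb C^r)$ such that
$$
\limsup_{\lambda\to\infty}\frac{|S_\lambda f(x)|}{\psi(\lambda)}=\infty\quad\text{for almost every }x\in X.
$$
\item For every positive nondecreasing function $\omega(t)=o((\log t)^{1/2})$ there is a bounded continuous $f\in L^2(X;\mathbb C^r)$ satisfying \eqref{weyl} such that $\limsup_{\lambda\to\infty}|S_\lambda f(x)|=\infty$ for almost every $x\in X$.
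\end{enumerate}
In both cases $f$ is orthogonal to the kernel of $A$, and every $S_\lambda f$ is continuous.
\end{thm}

There is no restriction on the lower order terms or on the multiplicity of $a$, and the direction of $\zeta$ need not be rational.

\begin{cor}\label{examples}
The conclusions of Theorem \ref{div} hold for the following operators.
\begin{enumerate}[(i)]
\item The Maxwell operator \eqref{maxwell} of any biaxial crystal. The field $f$ is then divergence free.
\item The elasticity operator \eqref{cubic}, if $c_{11}-c_{12}\ne2c_{44}$ and $c_{12}+c_{44}\neq0$.
\item For any $n\ge3$ and $0<|\delta|<2$, the strongly elliptic system
$$
-\Delta+\delta D_3\begin{bmatrix}D_2&D_1\\ D_1&-D_2\end{bmatrix}.
$$
\end{enumerate}
\end{cor}

Thus Luzin's problem for constant coefficient elliptic systems has a negative answer in every dimension $n\ge3$. A scalar operator has no conical point, and our method does not decide the problem for the Laplacian itself. Nor do we know whether the exponents in Theorem \ref{div} are optimal.

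\subsection*{Strategy of proof of Theorem \ref{div}}
The proof rests on the observation that, near a conical point, the order of the eigenvalues contains a copy of a divergent rearrangement.

\subsubsection*{From the cone to a family of parabolas}
For a suitable plane of frequencies $\nu=y\alpha+z\beta$, the matrix $L(\nu)$ has an eigenvalue close to $z^2/y$ in the sector $|z|\ll y$. In the model case of a circular cone this is a tangent plane, and $z^2/y$ is comparable to the distance from the cone. The corresponding eigenvector is almost constant in the sector. The level curves of $z^2/y$ are parabolas which move apart at infinity. Hence any finite set of frequencies in this plane can be translated so that $z^2/y$ is close to a prescribed positive value on the whole set.

\subsubsection*{The tree}
We attach a wave to each vertex of a binary tree of height $m$. The wave at a vertex lives essentially on the set where the waves at its ancestors have prescribed signs. If each vertex is summed between its two subtrees, then a suitable partial sum collects the waves with positive real part. That sum has size $m$, whereas the total sum has size $\sqrt m$.

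This ordering comes from the theory of rearranged Haar series \cite{kassaa}. Its use with Fourier multipliers is due to Karagulyan \cite{kara1}, who applied it to directional Hilbert transforms. Guo, Roos, Seeger and Yung \cite{grsy} adapted his argument to Hilbert transforms along families of homogeneous curves. These are the works closest to ours. We give a self-contained version with explicit frequency bounds, and keep the total sum bounded by means of a complex Riesz product. The passage to a set of full measure uses Calder\'on's method of random translations \cite[Chapter XIII]{zyg}.

\subsection*{Optimality of the Rademacher--Menshov bound}
For $X=\mathbb T^n$, let $\mathcal C_A(R)$ be the best constant in the inequality
$$
\Big\|\sup_\lambda|S_\lambda f|\Big\|_{L^2}\le\mathcal C_A(R)\|f\|_{L^2},\qquad\operatorname{supp}\widehat f\subset\{|\xi|\le R\}.
$$
Such an $f$ is a sum of $O(R^n)$ orthogonal eigenfunctions, so the Rademacher--Menshov inequality yields $\mathcal C_A(R)\lesssim\log R$. This bound uses nothing but orthogonality. Our second theorem shows that it cannot be improved for elliptic systems.

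\begin{thm}\label{sharp}
Let $A$ be the strongly elliptic $2\times2$ system on $\mathbb T^3$ with the symbol
\begin{align}\label{fourth}
A(\xi)=\xi_3^4+|\xi'|^4+\xi_3^2\big(\xi'\otimes\xi'+\operatorname{diag}(1,0)\big),\qquad\xi'=(\xi_1,\xi_2).
\end{align}
Then $\mathcal C_A(R)\approx\log R$ for $R\ge2$.
\end{thm}

Here one eigenvalue orders the frequencies by the slope $\xi_2/\xi_1$. We then use a periodic form of the example which gives the logarithmic lower bound for maximal directional Hilbert transforms \cite{dem}. Karagulyan \cite{kara3} used that bound in the same way for a rearranged trigonometric system.

\subsection*{Organisation}
Section 2 contains the linear algebra and the proof of Corollary \ref{examples}. In Section 3 we derive Theorem \ref{div} from a statement at one spectral scale (Proposition \ref{block}). Section 4 reduces that statement to estimates for scalar trigonometric polynomials (Proposition \ref{tree}), which are established in Section 5. Theorem \ref{sharp} is proved in Section 6.

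\subsection*{Notation}
The letter $C$ and the constants implicit in $\lesssim$, $\approx$ and $O(\cdot)$ depend only on $A$ and on the choices made in Section 2. A scalar added to a matrix stands for that multiple of the identity. Tori carry the normalised Lebesgue measure, and $\mathbb E\,g$ is the mean of a periodic function $g$. Subsets of $\mathbb T^n$ are identified with periodic subsets of $\mathbb R^n$.

To treat both choices of $X$ at once, let $\sigma$ be the unit point mass at the origin if $X=\mathbb T^n$, and the normalised Lebesgue measure on the unit ball if $X=\mathbb R^n$. Put
$$
\chi(x)=\int e^{i\theta\cdot x}\,d\sigma(\theta).
$$
Then $\chi\in L^2(X)$ and $|\chi|\le1$. Since $\chi$ is real analytic and $\chi(0)=1$, we have $\chi\ne0$ almost everywhere.

\section{Preliminary setup}
We fix a conical point $(\zeta,a)$. Replacing $A$ by $-A$ does not change $S_\lambda$, so we may assume $a>0$.

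\subsection{Analysis near a conical point}
We need Rellich's theorem \cite[Chapter II, \S6]{kato}: if $L_1,L_2$ are Hermitian matrices, then $L_1+sL_2$ has an orthonormal basis of eigenvectors $v_j(s)$, with eigenvalues $\ell_j(s)$, all depending real analytically on $s\in\mathbb R$.

\begin{lem}\label{plane}
There are $\alpha,\beta\in\mathbb R^n$ with $\alpha\ne0$, and real analytic functions $\ell:\mathbb R\to\mathbb R$ and $v:\mathbb R\to\operatorname{Ran}\Pi$, such that $|v(s)|=1$ and
$$
L(\alpha+s\beta)v(s)=\ell(s)v(s),\qquad\ell(s)=s^2+O(|s|^3)\quad\text{as }s\to0.
$$
\end{lem}

\begin{proof}
Choose $\nu_1,\nu_2$ so that $L_1=L(\nu_1)$ and $L_2=L(\nu_2)$ do not commute, and apply Rellich's theorem on $\operatorname{Ran}\Pi$. Some $\ell_j$ is not affine. This is a theorem of Motzkin and Taussky \cite{motau}, and we recall the argument. We have $\ell_j'(0)=\langle L_2v_j(0),v_j(0)\rangle$. If all $\ell_j$ were affine, the coefficient of $s^2$ in $\operatorname{tr}(L_1+sL_2)^2=\sum_j\ell_j(s)^2$ would give
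$$
\operatorname{tr}L_2^2=\sum_j\langle L_2v_j(0),v_j(0)\rangle^2.
$$
Then $L_2$ would be diagonal in the basis $\{v_j(0)\}$, and so would commute with $L_1$.

Take $j$ and $s_0$ with $\ell_j''(s_0)\ne0$. Set $\kappa=2/\ell_j''(s_0)$, $v(s)=v_j(s_0+s)$ and
$$
\alpha=\kappa\Big(\nu_1+s_0\nu_2-\frac{\ell_j(s_0)}{da}\zeta\Big),\qquad\beta=\kappa\Big(\nu_2-\frac{\ell_j'(s_0)}{da}\zeta\Big).
$$
Since $L(\zeta)=da\,\Pi$, the assertion holds with
$$
\ell(s)=\kappa\big(\ell_j(s_0+s)-\ell_j(s_0)-s\ell_j'(s_0)\big).
$$
Finally $\alpha\ne0$, because $L(\alpha)$ does not commute with $L_2$.
\end{proof}

\subsection{Spectral localisation}
The next lemma transfers information from $L$ to the full symbol at high frequency.

\begin{lem}\label{quasi}
Let $N\ge1$, $|\nu|\le N$, $t\in\mathbb R$ and $g>0$, and let $w\in\operatorname{Ran}\Pi$ be a unit vector. Suppose that the interval $\mathcal J$ contains all numbers $aN^d+t'N^{d-1}$ with $|t'-t|\le g$. Then
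$$
\big|w-\mathbf 1_{\mathcal J}(A(N\zeta+\nu))w\big|\lesssim\frac{|\nu|}N+\frac1g\Big(|(L(\nu)-t)w|+1+\frac{|\nu|(|\nu|+|t|)}N\Big).
$$
\end{lem}

\begin{proof}
With $T=(\nu\cdot\nabla A^0)(\zeta)$, Taylor's formula gives
$$
A(N\zeta+\nu)=N^dA^0(\zeta)+N^{d-1}T+O(N^{d-1}+N^{d-2}|\nu|^2).
$$
The matrix $A^0(\zeta)-a$ is invertible on $\ker\Pi$. Define
$$
w'=w-N^{-1}(A^0(\zeta)-a)^{-1}(1-\Pi)Tw,
$$
so that $|w'-w|\lesssim|\nu|/N$. Since $N^d(A^0(\zeta)-a)w'=-N^{d-1}(1-\Pi)Tw$ and $\Pi Tw=L(\nu)w$, we obtain
$$
\big(A(N\zeta+\nu)-aN^d-tN^{d-1}\big)w'=N^{d-1}\Big[(L(\nu)-t)w+O\Big(1+\frac{|\nu|(|\nu|+|t|)}N\Big)\Big].
$$
By the spectral theorem, the norm of the left side is at least $gN^{d-1}$ times the norm of $w'-\mathbf 1_{\mathcal J}(A(N\zeta+\nu))w'$. The lemma follows.
\end{proof}

\subsection{Conical points of the examples}
\begin{proof}[Proof of Corollary \ref{examples}]
By Theorem \ref{div} it is enough to find a conical point in each case.

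(i) Put $\eta=\varepsilon^{-1}$. The symbol is real symmetric, and $A(\xi)v\cdot v=\eta(\xi\times v)\cdot(\xi\times v)$ for $v\in\mathbb R^3$. Let $a$ be the middle eigenvalue of $\eta$, with unit eigenvector $e_2$. By the intermediate value theorem there is a unit vector $e_1\perp e_2$ with $\eta e_1\cdot e_1=a$. Set $e_3=e_1\times e_2$ and $b=\eta e_1\cdot e_3$. We have $b\neq0$, for otherwise $e_1$ would be a second eigenvector with eigenvalue $a$.

In the basis $e_1,e_2,e_3$ we have $A(e_3)=\operatorname{diag}(a,a,0)$. Take $\zeta=e_3$. For real $\nu,v\perp e_3$,
$$
L(\nu)v\cdot v=2\eta(e_3\times v)\cdot(\nu\times v)=2bv_2(\nu_2v_1-\nu_1v_2).
$$
Therefore
$$
L(e_1)=\begin{bmatrix}0&0\\0&-2b\end{bmatrix},\qquad L(e_2)=\begin{bmatrix}0&b\\ b&0\end{bmatrix},
$$
and these matrices do not commute. The field $f$ is divergence free because the kernel of $A$ contains all gradients.

(ii) Take $\zeta=(1,1,1)$. Then $A(\zeta)=a+(c_{12}+c_{44})\zeta\otimes\zeta$ with $a=c_{11}-c_{12}+c_{44}>0$, so the eigenspace of $a$ is $\zeta^\perp$. For the standard basis vectors $e_j$,
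$$
L(e_j)=2c_{44}\Pi+2(c_{11}-c_{12}-2c_{44})\,\Pi e_j\otimes\Pi e_j.
$$
We have $|\Pi e_j|^2=\frac23$ and $\Pi e_1\cdot\Pi e_2=-\frac13$. Thus $\Pi e_1$ and $\Pi e_2$ are neither parallel nor orthogonal, and $L(e_1)$ does not commute with $L(e_2)$.

(iii) Take $\zeta=e_3$ and $a=1$. Then $\Pi$ is the identity, and
$$
L(e_1)=\delta\begin{bmatrix}0&1\\1&0\end{bmatrix},\qquad L(e_2)=\delta\begin{bmatrix}1&0\\0&-1\end{bmatrix}
$$
do not commute.
\end{proof}

\section{Proof of Theorem \ref{div}}
For a positive integer $m$ we set
$$
N_m=4^{10m^2},\qquad\mathcal K_m=\big[\tfrac12aN_m^d,\;2aN_m^d\big].
$$
The intervals $\mathcal K_m$ are disjoint, and $\log\lambda\approx m^2$ on $\mathcal K_m$ when $m$ is large. The function in Theorem \ref{div} is a sum of the following blocks.

\begin{prop}\label{block}
For every sufficiently large $m$ there is a set $E_m\subset\mathbb T^n$ of measure at least $\frac1{32}$ with the following property. For each $x_0\in\mathbb T^n$ there is a continuous function $f:X\to\mathbb C^r$ such that
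\begin{enumerate}[(a)]
\item $\|f\|_{L^2}+\|f\|_{L^\infty}\le C$ and $\operatorname{supp}\widehat f\subset\{|\xi|\le CN_m\}$;
\item $f=\mathbf 1_{\mathcal K_m}(A)f$;
\item whenever $x-x_0\in E_m$, there are $\lambda,\lambda'\in\mathcal K_m$ with
$$
|S_\lambda f(x)-S_{\lambda'}f(x)|\ge\tfrac1{32}\sqrt m\,|\chi(x)|-1.
$$
\end{enumerate}
\end{prop}

We assume this proposition and prove the theorem. Choose large integers $m_1<m_2<\cdots$ with $m_j\ge16^j$ such that
\begin{align}\label{choice}
\sup_{\mathcal K_{m_j}}\psi\le4^{-j}\sqrt{m_j}\quad\text{in case (i)},\qquad\omega(CN_{m_j})\le16^{-j}m_j\quad\text{in case (ii)}.
\end{align}
The growth assumptions on $\psi$ and $\omega$ make this possible. Put $\gamma_j=2^{-j}$ in case (i) and $\gamma_j=2^j/\sqrt{m_j}$ in case (ii). In both cases $\gamma_j\le2^{-j}$.

Let $x_1,x_2,\dots$ be independent and uniformly distributed in $\mathbb T^n$. For fixed $x$, the events $x-x_j\in E_{m_j}$ are independent and have probability at least $\frac1{32}$. By the Borel--Cantelli lemma and Fubini's theorem, we can fix the points $x_j$ so that almost every $x\in X$ satisfies
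\begin{align}\label{often}
\chi(x)\ne0,\qquad x-x_j\in E_{m_j}\ \text{ for infinitely many }j.
\end{align}

Let $f_j$ be the function given by Proposition \ref{block} for $m_j$ and $x_j$, and define
$$
f=\sum_j\gamma_jf_j.
$$
By (a) the series converges uniformly and in $L^2$. In case (ii) we also have $\gamma_j\|\omega(|D|)^{1/2}f_j\|_{L^2}\lesssim2^{-j}$ by \eqref{choice}, so \eqref{weyl} holds. By (b), $f$ is orthogonal to $\ker A$, and only finitely many $f_j$ contribute to any given $S_\lambda f$. Hence $S_\lambda f$ has bounded Fourier support and is continuous.

For $\lambda,\lambda'\in\mathcal K_{m_j}$, property (b) gives $(S_\lambda-S_{\lambda'})f=\gamma_j(S_\lambda-S_{\lambda'})f_j$. Let $x$ satisfy \eqref{often}. By (c), for infinitely many $j$ there is $\lambda_j\in\mathcal K_{m_j}$ with
$$
|S_{\lambda_j}f(x)|\ge\tfrac1{128}\gamma_j\sqrt{m_j}\,|\chi(x)|.
$$
The factor $\gamma_j\sqrt{m_j}$ is at least $2^j\psi(\lambda_j)$ in case (i), and equals $2^j$ in case (ii). This proves Theorem \ref{div}, subject to Proposition \ref{block}.

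\section{Proof of Proposition \ref{block}}
We consider words $I=(I_1,\dots,I_k)$ with letters $\pm1$ and length $|I|=k\le m$, including the empty word. Words of length less than $m$ are called \emph{nodes}, and words of length $m$ are called \emph{leaves}. We write $H\preceq I$ if $H$ is an initial segment of $I$, and $H\prec I$ if in addition $H\neq I$. Each word receives the label
$$
\tau_I=2+\sum_{j=1}^{|I|}I_j2^{-j}\in(1,3).
$$
The labels are distinct integer multiples of $2^{-m}$.

\begin{prop}\label{tree}
Let $m$ be sufficiently large. Suppose that a nonzero vector $\mu_I\in\mathbb Z^n$ is given for each node $I$, and that
\begin{align}\label{lac}
|\mu_I|\ge m^4|\mu_H|\quad\text{whenever }H\prec I.
\end{align}
Then there are scalar trigonometric polynomials $F_I^+,F_I^-$, indexed by the nodes, with the following properties.
\begin{enumerate}[(1)]
\item $F_I^\pm$ is a sum of at most $(2m^2+3)^m$ terms $c\,e^{i\nu\cdot x}$ with $|c|\le1$ and
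\begin{align}\label{freq}
\nu=\pm\Big(\mu_I+\sum_{H\prec I}n_H\mu_H\Big),\qquad n_H\in\mathbb Z,\quad|n_H|\le m^2+1.
\end{align}
\item $\big|\sum_I(F_I^++F_I^-)\big|\le3$ everywhere.
\item On a set $E\subset\mathbb T^n$ of measure at least $\frac1{32}$,
$$
\max_{|J|=m}\Big|\sum_{I:\,\tau_I<\tau_J}F_I^+\Big|\ge\frac{\sqrt m}{32}.
$$
\end{enumerate}
\end{prop}

We postpone the proof to Section 5. Our task here is to choose the vectors $\mu_I$ so that $A$ orders the polynomials $F_I^\pm$ according to the numbers $\pm\tau_I$.

\subsection{Choice of the frequencies}
Let $\alpha,\beta,\ell,v$ be as in Lemma \ref{plane}, and put
$$
B=4^m,\qquad M=B^{m+1},\qquad N=N_m=B^{10m}.
$$
For a node $I$ define
$$
y_I=B^{2(m+|I|)},\qquad z_I=\sqrt{\tau_I}\,B^{m+|I|},
$$
so that $z_I^2/y_I=\tau_I$. Let $\mu_I$ be a point of $\mathbb Z^n$ nearest to $M(y_I\alpha+z_I\beta)$, and let $k_0$ be a point of $\mathbb Z^n$ nearest to $N\zeta$. Since $\alpha\ne0$, we have $|\mu_I|\approx My_I$ for large $m$, and \eqref{lac} holds. We apply Proposition \ref{tree} and take $E_m=E$.

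Next we introduce the spectral windows
$$
\Lambda(\tau)=aN^d+\tau MN^{d-1},\qquad\mathcal J_I^\pm=\big\{\Lambda(\tau):|\tau\mp\tau_I|\le2^{-m-1}\big\}.
$$
For large $m$ we have $\Lambda([-4,4])\subset\mathcal K_m$. We claim that for every $\nu$ of the form \eqref{freq} and every $|\theta|\le1$,
\begin{align}\label{conc}
\big|v(0)-\mathbf 1_{\mathcal J_I^\pm}(A(k_0+\nu+\theta))v(0)\big|\lesssim B^{-m}=4^{-m^2},
\end{align}
where the sign is the one in \eqref{freq}.

To see this, put $y=y_I+\sum_{H\prec I}n_Hy_H$ and $z=z_I+\sum_{H\prec I}n_Hz_H$. Summing geometric series, we find
$$
y=y_I\big(1+O(m^2B^{-2})\big),\qquad z=z_I\big(1+O(m^2B^{-1})\big).
$$
Hence $s:=z/y=O(B^{-m})$, and Lemma \ref{plane} gives
\begin{align}\label{label}
y\ell(s)=\frac{z^2}y\big(1+O(|s|)\big)=\tau_I+O(m^24^{-m}).
\end{align}
Collecting the rounding errors, we can write
$$
k_0+\nu+\theta=N\zeta+\widetilde\nu,\qquad\widetilde\nu=\pm My(\alpha+s\beta)+O(m^3),\qquad|\widetilde\nu|\lesssim B^{5m-1}.
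$$
We apply Lemma \ref{quasi} to $\widetilde\nu$ with
$$
w=v(s),\qquad t=\pm My\ell(s),\qquad g=2^{-m-2}M,\qquad\mathcal J=\mathcal J_I^\pm.
$$
The hypothesis on $\mathcal J$ holds for large $m$, because the error in \eqref{label} is then at most $2^{-m-2}$. By Lemma \ref{plane} we have $|(L(\widetilde\nu)-t)w|\lesssim m^3$. Also $|t|\le4M$, so $|\widetilde\nu|(|\widetilde\nu|+|t|)\lesssim N$. The bound in Lemma \ref{quasi} is therefore
$$
O\big(B^{-5m}+m^32^mB^{-m-1}\big)=O(B^{-m}).
$$
Since $|v(s)-v(0)|\lesssim B^{-m}$, this proves \eqref{conc}.

\subsection{Construction of the block}
Given $x_0$, define
$$
f_I^\pm(x)=\sum c\,e^{-i\nu\cdot x_0}\int e^{i(k_0+\nu+\theta)\cdot x}\,\mathbf 1_{\mathcal J_I^\pm}(A(k_0+\nu+\theta))v(0)\,d\sigma(\theta),
$$
where the sum runs over the terms $c\,e^{i\nu\cdot x}$ of $F_I^\pm$. By construction,
\begin{align}\label{exact}
f_I^\pm=\mathbf 1_{\mathcal J_I^\pm}(A)f_I^\pm.
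\end{align}
There are fewer than $2^m$ nodes. Thus \eqref{conc} and property (1) give, for $p=2,\infty$ and large $m$,
\begin{align}\label{error}
\sum_{I,\pm}\big\|f_I^\pm-\chi\,e^{ik_0\cdot x}F_I^\pm(\cdot-x_0)v(0)\big\|_{L^p}\le C\,2^m(2m^2+3)^m4^{-m^2}\le1.
\end{align}

Set $f=\sum_I(f_I^++f_I^-)$. All its frequencies are $O(N)$, so (a) follows from \eqref{error} and property (2). Assertion (b) follows from \eqref{exact}.

For (c), let $J$ be a leaf. Every window $\mathcal J_I^-$ lies in $(0,\Lambda(0))$, and every window $\mathcal J_I^+$ lies above $\Lambda(0)$. Since $|\tau_I-\tau_J|\ge2^{-m}$ for each node $I$, the window $\mathcal J_I^+$ lies below $\Lambda(\tau_J)$ if $\tau_I<\tau_J$, and above it otherwise. By \eqref{exact},
$$
S_{\Lambda(\tau_J)}f-S_{\Lambda(0)}f=\sum_{I:\,\tau_I<\tau_J}f_I^+.
$$
Now (c) is a consequence of \eqref{error} and property (3). This completes the proof of Proposition \ref{block}.

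\section{Tree estimates: Proof of Proposition \ref{tree}}
Write $\phi_I=\mu_I\cdot x$, and fix a node $I$ for the moment. By \eqref{lac} there is no nontrivial relation $\sum_{H\preceq I}n_H\mu_H=0$ with integers $|n_H|\le2m^2+1$. Indeed, the last nonzero term would exceed the sum of the others, since $m(2m^2+1)<m^4$. We obtain the following rule.

\begin{quote}
$(*)$ If a trigonometric polynomial in the variables $(\phi_H)_{H\preceq I}$ has degree at most $2m^2+1$ in each of them, then its mean over $x\in\mathbb T^n$ can be computed as if the $\phi_H$ were independent and uniformly distributed.
\end{quote}

\subsection{The polynomials and the upper bound}
Let $h$ be the following Fej\'er mean of $\operatorname{sgn}\cos\phi$:
$$
h(\phi)=\frac4\pi\sum_{\substack{1\le j<m^2\\ j\ \mathrm{odd}}}(-1)^{\frac{j-1}2}\Big(1-\frac j{m^2}\Big)\frac{\cos j\phi}j.
$$
Then $|h|\le1$ and $h(\phi+\pi)=-h(\phi)$. By Parseval's identity,
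$$
1-\mathbb E\,h^2\lesssim\sum_{j\ge1}j^{-2}\min\{1,j/m^2\}\lesssim m^{-2}\log m.
$$
The functions $w_\pm=\frac12(1\pm h)$ are nonnegative and have sum $1$. For large $m$,
\begin{align}\label{weights}
\mathbb E\big[w_+(\phi)e^{i\phi}\big]=\frac{1-m^{-2}}\pi\ge\frac14,\qquad q:=\mathbb E\big[w_+^2+w_-^2\big]=\frac{1+\mathbb E\,h^2}2\ge1-\frac1{2m}.
\end{align}

For a word $I$, let $I|j$ be its initial segment of length $j$, and define
$$
W_I=\prod_{j=0}^{|I|-1}w_{I_{j+1}}(\phi_{I|j}),\qquad G_I=\prod_{j=0}^{|I|-1}\Big(1+\frac i{\sqrt m}\cos\phi_{I|j}\Big).
$$
Empty products equal $1$. We have $W_I\ge0$ and
\begin{align}\label{partition}
\sum_{|I|=k}W_I=1,\qquad\sum_{J\succeq I,\ |J|=m}W_J=W_I,\qquad|G_I|\le\Big(1+\frac1m\Big)^{\frac m2}\le\sqrt e.
\end{align}
For each node $I$ we set
$$
F_I^\pm=\frac i{2\sqrt m}W_IG_Ie^{\pm i\phi_I}.
$$

As a polynomial in the independent variables $(\phi_H)_{H\prec I}$, the product $W_IG_I$ has degree at most $m^2+1$ in each variable and is bounded by $\sqrt e$. Its coefficients obey the same bound, and (1) follows. Next, the identity $w_++w_-=1$ gives
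$$
\sum_{|I|=k+1}W_IG_I-\sum_{|I|=k}W_IG_I=\sum_{|I|=k}(F_I^++F_I^-).
$$
Summing over $0\le k<m$ and using \eqref{partition}, we get
$$
\Big|\sum_I(F_I^++F_I^-)\Big|=\Big|\sum_{|J|=m}W_JG_J-1\Big|\le\sqrt e+1<3.
$$
This is (2).

\subsection{The lower bound}
For a leaf $J$ put $\Sigma_J=\sum_{I:\,\tau_I<\tau_J}F_I^+$, and let $\Sigma^*=\max_J|\Sigma_J|$. By \eqref{partition},
\begin{align}\label{twosided}
\Big|\sum_{|J|=m}W_J\Sigma_J\Big|\le\Sigma^*\le\sum_I|F_I^+|\le\sqrt m.
\end{align}
We shall compute the mean of the sum on the left.

Every word beginning with $(H,+)$ has label greater than $\tau_H$, and every word beginning with $(H,-)$ has label less than $\tau_H$. Thus, for a node $I$ and a leaf $J$, we have $\tau_J>\tau_I$ in exactly two situations. Either $(I,+)\preceq J$, or there is $H$ with $(H,-)\preceq I$ and $(H,+)\preceq J$. By \eqref{partition},
$$
\sum_{|J|=m,\ \tau_J>\tau_I}W_J=W_Iw_+(\phi_I)+\sum_{H:\,(H,-)\preceq I}W_{(H,+)}.
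$$
The last sum involves only the variables $\phi_H$ with $H\prec I$. By $(*)$, its product with $F_I^+$ has mean zero. Applying $(*)$ to the first term as well, we obtain
$$
\mathbb E\sum_{|J|=m}W_J\Sigma_J=\frac i{2\sqrt m}\,\mathbb E\big[w_+(\phi)e^{i\phi}\big]\sum_{k=0}^{m-1}\sum_{|I|=k}\prod_{j=1}^k\mathbb E\Big[w_{I_j}(\phi)^2\Big(1+\frac i{\sqrt m}\cos\phi\Big)\Big].
$$
The function $w_+^2+w_-^2$ has period $\pi$, so it is orthogonal to $\cos\phi$. Hence the sum over $|I|=k$ equals $q^k$, and $q^k\ge\frac12$ by \eqref{weights}. It follows from \eqref{weights} and \eqref{twosided} that
$$
\mathbb E\,\Sigma^*\ge\frac1{2\sqrt m}\cdot\frac14\cdot\frac m2=\frac{\sqrt m}{16}.
$$
Since $\Sigma^*\le\sqrt m$, the set $E=\{\Sigma^*\ge\sqrt m/32\}$ has measure at least $\frac1{32}$. This proves (3), and the proof of Theorem \ref{div} is complete.

\section{Optimality: Proof of Theorem \ref{sharp}}
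Only the lower bound needs proof. Since $\mathcal C_A(R)\ge1$, we may assume that $R$ is large. Put
$$
K=\lfloor(R/2)^{1/11}\rfloor,\qquad M=K^3,\qquad N=K^{11},
$$
and let $\Gamma=\{k\in\mathbb Z^2:1\le k_1\le K,\ 0\le k_2\le k_1\}$. For $k\in\Gamma$ we have $|(Mk,N)|\le R$, and \eqref{fourth} gives
$$
A(Mk,N)=N^4+M^4|k|^4+N^2\big(M^2k\otimes k+\operatorname{diag}(1,0)\big).
$$
The kernel of $M^2k\otimes k$ is spanned by $(-k_2,k_1)/|k|$, and its other eigenvalue is at least $M^2$. By first order perturbation theory, $A(Mk,N)$ has an eigenvalue
$$
\lambda_k=N^4+N^2\Big(\frac{k_2^2}{|k|^2}+O(K^{-6})\Big),
$$
with a unit eigenvector within $O(K^{-6})$ of $(-k_2,k_1)/|k|$. Let $u_k$ be the multiple of this eigenvector whose second component is $1$. Then $|u_k|\lesssim1$, since $k_1/|k|\ge1/\sqrt2$.

The quotient $k_2^2/|k|^2$ is an increasing function of $k_2/k_1$, and its distinct values on $\Gamma$ differ by at least $(2K^2)^{-2}$. Consequently, for each $s\in[0,1]$ there is $\lambda>0$ such that
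\begin{align}\label{slope}
\{k\in\Gamma:\lambda_k\le\lambda\}=\{k\in\Gamma:k_2\le sk_1\}.
\end{align}
With $x'=(x_1,x_2)$, define
$$
f(x)=e^{iNx_3}\sum_{k\in\Gamma}\frac{e^{iMk\cdot x'}}{k_1}u_k,\qquad T_s(y)=\sum_{k\in\Gamma,\ k_2\le sk_1}\frac{e^{ik\cdot y}}{k_1}.
$$
Then $\|f\|_{L^2}^2\lesssim\log K$. Taking second components and using \eqref{slope}, we see that
\begin{align}\label{dominate}
\sup_\lambda|S_\lambda f(x)|\ge\sup_{0\le s\le1}|T_s(Mx')|.
\end{align}

Consider the region $\Omega=\{K^{-1/4}\le y_2\le1,\ -y_2\le y_1\le-y_2/2\}$. For $y\in\Omega$ choose $s=-y_1/y_2$. Summation in $k_2$ gives
$$
(e^{iy_2}-1)T_s(y)=\sum_{j=1}^K\frac{e^{i(\lfloor sj\rfloor+1-sj)y_2}}j-\sum_{j=1}^K\frac{e^{ijy_1}}j.
$$
All phases in the first sum lie in $[0,1]$, so its real part is at least $\frac12\log K$. In the second sum we estimate the terms with $j\le1/|y_1|$ trivially and sum the others by parts. Its modulus is thus at most $\log(1/|y_1|)+C\le\frac14\log K+C'$. Therefore $|T_s(y)|\gtrsim y_2^{-1}\log K$ on $\Omega$.

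The map $x'\mapsto Mx'$ preserves the measure on $\mathbb T^2$, so \eqref{dominate} yields
$$
\Big\|\sup_\lambda|S_\lambda f|\Big\|_{L^2}^2\gtrsim(\log K)^2\int_{K^{-1/4}}^1\frac{dy_2}{y_2}\approx(\log K)^3\gtrsim(\log R)^2\|f\|_{L^2}^2.
$$
Hence $\mathcal C_A(R)\gtrsim\log R$, and Theorem \ref{sharp} is proved.

\end{document}
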